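\documentclass[11pt,letterpaper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\Es}{\mathrm{Es}}
\newcommand{\one}{\mathbf{1}}

\title{Fractal dimension of domain walls in a three-dimensional disordered elastic medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A domain wall is the surface along which the ground state of a disordered system changes when a part of the boundary is displaced. We study domain walls in the discrete Gaussian model on a random substrate, a lattice model of an elastic medium pinned by periodic disorder. Using an exact correspondence between ground states and uniform spanning trees, we prove that in a three-dimensional box of side $L$ the wall has area of order $L^{1+\beta}$, where $\beta\approx1.624$ is the growth exponent of loop-erased random walk. The wall has vanishing density in dimension four, and positive density in all higher dimensions.
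\end{abstract}

\section{Introduction}

The scaling theory of disordered systems describes a glassy phase through the domain walls that appear in its ground state when the boundary condition is changed \cite{BM87,FH88}. In a sample of side $L$, a wall is expected to have energy of order $L^{\theta}$ and area of order $L^{d_f}$. Further predictions, such as the sensitivity of the ground state to a small change of the disorder, are expressed through these two exponents. In three dimensions, what is known about the fractal dimension $d_f$ comes from simulations.

This paper concerns elastic media pinned by disorder that is periodic in the displacement. Such media model charge density waves and flux lattices in superconductors, and in three dimensions they are expected to form the so-called Bragg glass \cite{GL95,Fi97}. A standard lattice version is the discrete Gaussian model on a random substrate \cite{TD90,RB97}. For this class of models a statistical symmetry predicts $\theta=d-2$, but it does not fix $d_f$. Simulations give $d_f\approx1.25$ in the plane \cite{Mi00,SKSR09}. In three dimensions, McNamara, Middleton and Zeng \cite{MMZ99} computed exact ground states and found $d_f\approx2.60$. To our knowledge this number has had no theoretical derivation, and neither of the inequalities $2<d_f<3$ has been proved. The rigorous work on surfaces in random environments, see \cite{DHP23,DEHP24}, deals mainly with fluctuations of the height and of the energy.

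The loop-erased random walk is the simple path obtained from a random walk by erasing its loops in chronological order. In $\Z^3$, the loop-erased walk from the centre of a ball of radius $n$ to its boundary has mean length of order $n^{\beta}$ \cite{Sh18,LS19}. The growth exponent satisfies $1<\beta\le5/3$ \cite{La99}, and numerically $\beta\approx1.624$ \cite{Wi10}.

Let $Q_L=[-L,L]^d\cap\Z^d$. Give the vertices of $Q_L$ independent substrate heights $\omega_v$, uniform in $[0,1)$, and minimize $\sum_{u\sim v}(\phi_u-\phi_v)^2$ over functions with $\phi_v\in\omega_v+\Z$ and with prescribed real values $g$ on $\partial Q_L$. Then raise the boundary values by $1$ on the upper half $\{x\in\partial Q_L:x_d>0\}$ and minimize again. The domain wall $W_L$ is the set of edges on which the gradients of the two minimizers differ. We prove the following results.

\begin{theorem}\label{main}
Let $d=3$. There are constants $c,C>0$ such that, for all sufficiently large $L$ and all boundary values $g$,
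\begin{equation}\label{mean}
cL^{1+\beta}\le\EE|W_L|\le CL^{1+\beta},
\end{equation}
and
\begin{equation}\label{tail}
\PP\big(|W_L|\le L^{1+\beta}/t\big)\le C\exp(-ct^{1/\beta})\qquad\text{for all }t\ge1.
\end{equation}
Moreover, for every $u\in Q_{L/2}$,
\begin{equation}\label{point}
cL^{\beta-2}\le\PP(u\text{ is an endpoint of an edge of }W_L)\le CL^{\beta-2}.
\end{equation}
\end{theorem}

\begin{theorem}\label{high}
Uniformly in $g$, as $L\to\infty$, we have $\EE|W_L|=o(L^4)$ if $d=4$, and $\EE|W_L|\ge cL^d$ for some $c=c(d)>0$ if $d\ge5$.
\end{theorem}

By (\ref{mean}) and (\ref{tail}), the ratio $|W_L|/L^{1+\beta}$ is tight in $(0,\infty)$. Hence the fractal dimension, defined by counting edges as in \cite{MMZ99}, exists and equals
\[
d_f=1+\beta\in(2,8/3].
\]
Numerically $d_f\approx2.624$. The simulations of \cite{MMZ99} use another lattice model, believed to be in the same universality class. We do not prove universality: our argument needs both the quadratic interaction and the uniform distribution of the substrate.

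Both theorems rest on an identity in law, Theorem \ref{law} below. The set of vertices that move when a part of the boundary is raised is distributed as the set of vertices that a wired uniform spanning tree connects to that part. An edge therefore lies in the wall when the branches from its two endpoints avoid each other and end on different sides. In three dimensions this has probability of order $L^{\beta-2}$.

The convex geometry behind the identity is known. The Voronoi cells of the lattices of cuts and flows of a graph are zonotopes \cite{BHN97,MPSV20}, and a zonotope can be tiled by parallelepipeds indexed by bases \cite{Sh74}. Tilings obtained by orienting cycles with a linear functional appear in \cite{BBY19}, and the Voronoi cell of the flow lattice is decomposed according to spanning trees in \cite{dJS23}. What we add is a choice of functional for which each tile determines the response of the ground state to the boundary, together with the estimates that give the area. For a different optimization problem, the planar random assignment problem, a connection with uniform spanning trees was conjectured in \cite{CSS26}.

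\section{Background}

Throughout, $Q_r=[-r,r]^d\cap\Z^d$ and $B(u,r)=\{x\in\Z^d:|x-u|<r\}$. For a finite set $D\subset\Z^d$, we write $\partial D$ for the set of vertices outside $D$ that have a neighbor in $D$, and $E(D)$ for the set of edges with at least one endpoint in $D$. The positive constants $c,C$ depend only on $d$ and may change from line to line.

\subsection{Elastic medium}

Let $\Lambda\subset\Z^d$ be finite and let $E=E(\Lambda)$. Fix an orientation $e=(e^-,e^+)$ of each edge. For a function $f$ on $\Lambda\cup\partial\Lambda$, set $\nabla f(e)=f(e^+)-f(e^-)$. Define $\nabla^*:\R^E\to\R^\Lambda$ by
\[
\langle y,\nabla f\rangle=\sum_{v\in\Lambda}f(v)\,\nabla^*y(v)\qquad\text{for all $f$ vanishing on }\partial\Lambda,
\]
where $\langle\cdot,\cdot\rangle$ is the standard inner product on $\R^E$. The energy of a function $\phi$ is
\[
H(\phi)=\langle\nabla\phi,\nabla\phi\rangle .
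\]

Let $(\omega_v)_{v\in\Lambda}$ be independent and uniform in $[0,1)$, and let $g:\partial\Lambda\to\R$ be deterministic. A ground state $\phi^g$ is a minimizer of $H$ among the functions that equal $g$ on $\partial\Lambda$ and satisfy $\phi_v\in\omega_v+\Z$ on $\Lambda$. It is almost surely unique, see Lemma \ref{unif}. For $U\subset\partial\Lambda$, the domain wall is
\[
W=\{e\in E:\nabla\phi^{g+\one_U}(e)\ne\nabla\phi^g(e)\},
\]
where both ground states use the same $\omega$.

\subsection{Uniform spanning tree}\label{ust}

The wired graph of $\Lambda$ has edge set $E$, and all of $\partial\Lambda$ is identified to a single root. By the matrix-tree theorem, its number $Z$ of spanning trees is the determinant of the Dirichlet Laplacian on $\Lambda$. Let $\T_\Lambda$ be a uniformly chosen spanning tree.

We regard a spanning tree $T$ as a set of edges of $\Z^d$. Each $v\in\Lambda$ is then joined to $\partial\Lambda$ by a unique path in $T$, called its branch. For $U\subset\partial\Lambda$, put
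\[
A(T)=U\cup\{v\in\Lambda:\text{the branch of $v$ ends in }U\}.
\]

Wilson's algorithm \cite{Wi96} generates a uniform spanning tree of a finite connected graph as follows. Start from the root, and take the other vertices in any order. From each one, run a random walk until it hits the part of the tree already built, and add its loop erasure.

For $D\subset\Lambda$, let $\F_D$ be the $\sigma$-field generated by $\T_\Lambda\setminus E(D)$. Given $\F_D$, the set $\T_\Lambda\cap E(D)$ is a uniform spanning tree of the graph obtained by contracting the edges known to be present and deleting those known to be absent. We use two consequences. First, a random walk on this graph moves as a simple random walk on $\Z^d$ until it leaves $D$. Second, identifying all vertices outside $D$ gives the wired graph of $D$, and identifying vertices makes the tree stochastically smaller; see \cite{FM92} and \cite[Chapters 4 and 10]{LP16}. Hence
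\begin{equation}\label{dom}
\PP(\T_\Lambda\in\mathcal{A}\mid\F_D)\le\PP(\T_D\in\mathcal{A})
\end{equation}
for every decreasing event $\mathcal{A}$ that depends only on the edges of $E(D)$.

\subsection{Loop-erased random walk}

In this subsection $d=3$. Put
\[
\alpha=2-\beta\in[1/3,1).
\]
Let $S,S'$ be independent simple random walks from $0$, with exit times $\tau_D,\tau_D'$ from a set $D$. Write $\gamma_D=\LE(S[0,\tau_D])$ for the loop-erased walk in $D$, and $\gamma_\infty=\LE(S[0,\infty))$. Define
\[
\Es(n)=\PP\big(\gamma_{B(0,n)}\cap S'[1,\tau'_{B(0,n)}]=\emptyset\big).
\]
The next lemma collects the known results that we need.

\begin{lemma}\label{known}
\begin{enumerate}
\item[(a)] $cn^{-\alpha}\le\Es(n)\le Cn^{-\alpha}$ for $n\ge2$.
\item[(b)] There is $\delta\in(0,1/10]$ with the following property. Stop $\gamma_\infty$ and $S'$ when they first leave $Q_R$. Call the stopped paths $\lambda$ and $\lambda'$, omitting time $0$ from $\lambda'$, and call their endpoints $a$ and $b$. For all large $R$, with probability at least $cR^{-\alpha}$,
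\begin{equation}\label{sep}
\big(\lambda\cup(a+Q_{\delta R})\big)\cap\big(\lambda'\cup(b+Q_{\delta R})\big)=\emptyset .
\end{equation}
\item[(c)] There is $\kappa\ge4$ such that, if $D$ is finite and $B(0,\kappa l)\subset D$, the laws of $\gamma_D$ and $\gamma_\infty$, stopped on first leaving $B(0,l)$, are within a factor $2$ of each other.
\item[(d)] Given that $\gamma_D$ begins with a path $\lambda$ ending at $a\in D$, the rest of $\gamma_D$ is the loop erasure of a random walk from $a$, conditioned to leave $D$ before it returns to $\lambda$.
\end{enumerate}
\end{lemma}

Part (a) is \cite[Corollary 1.3]{LS19}. Part (b) combines the estimate of \cite{LS19} with the separation lemma of \cite{Sh18}; the two statements are given for cubes in \cite[Proposition 2.1 and Lemma 2.3]{LLS26}. Part (c) is \cite[Corollary 4.5]{Ma09}, and part (d) is \cite[Proposition 7.3.1]{La91}.

\section{Ground states and spanning trees}\label{exact}

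In this section we determine the law of the domain wall, for any finite $\Lambda\subset\Z^d$ and any $g$ and $U$. Elements of $\R^\Lambda$ are extended to $\partial\Lambda$ by $g$, and $\mathrm{vol}$ denotes Lebesgue measure on $\R^\Lambda$.

\subsection{The set of ground states}

Let $K$ be the set of all $\phi\in\R^\Lambda$ such that $H(\phi+h)\ge H(\phi)$ for every integer-valued $h$ vanishing on $\partial\Lambda$. This is the set of functions that are ground states for some substrate.

\begin{lemma}\label{unif}
The ground state $\phi^g$ exists and is almost surely unique. For every Borel set $\mathcal{C}\subset K$, we have $\PP(\phi^g\in\mathcal{C})=\mathrm{vol}(\mathcal{C})$.
\end{lemma}

\begin{proof}
The quadratic part of $H$ on $\R^\Lambda$ is positive definite, so a minimizer exists. For distinct $h,h'\in\Z^\Lambda$, the difference $H(\omega+h)-H(\omega+h')$ is a non-constant affine function of $\omega$, so it vanishes with probability $0$. Therefore almost every $\omega$ has exactly one integer translate in $K$, and
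\[
\PP(\phi^g\in\mathcal{C})=\int_{[0,1)^\Lambda}\#\{h\in\Z^\Lambda:\omega+h\in\mathcal{C}\}\,d\omega=\mathrm{vol}(\mathcal{C}).\qedhere
\]
\end{proof}

The following lemma shows that a single bounded flow can certify both ground states.

\begin{lemma}\label{cert}
Let $\phi\in\R^\Lambda$, and suppose that $y\in[-\frac12,\frac12]^E$ satisfies $\nabla^*y=\nabla^*\nabla\phi$. Then $\phi\in K$. Suppose further that $A\subset\Lambda\cup\partial\Lambda$ satisfies $A\cap\partial\Lambda=U$, and that
\begin{equation}\label{sat}
y(e)=-\tfrac12\nabla\one_A(e)\qquad\text{whenever }\nabla\one_A(e)\ne0.
\end{equation}
Then $h=\one_A$ minimizes $H(\phi+h)$ among integer-valued functions equal to $\one_U$ on $\partial\Lambda$.
\end{lemma}

\begin{proof}
For any integer-valued $h$ on $\Lambda\cup\partial\Lambda$,
\begin{equation}\label{expand}
H(\phi+h)-H(\phi)=\sum_{e\in E}\big[\nabla h(e)^2+2y(e)\nabla h(e)\big]+2\langle\nabla\phi-y,\nabla h\rangle .
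\end{equation}
Each bracket is nonnegative, because $k^2\ge|k|$ for integers $k$. Since $\nabla^*(\nabla\phi-y)=0$, the last term depends only on the boundary values of $h$, and it vanishes when these are zero. This proves that $\phi\in K$. Under (\ref{sat}), every bracket vanishes for $h=\one_A$, which proves the second statement.
\end{proof}

\subsection{Tiling by spanning trees}

Let $T$ be a spanning tree of the wired graph and let $e\notin T$. The unique cycle in $T\cup\{e\}$ gives a vector $z_{T,e}\in\ker\nabla^*$ that is supported on $T\cup\{e\}$ and has $z_{T,e}(e)=1$. Every $z\in\ker\nabla^*$ can be written as
\begin{equation}\label{basis}
z=\sum_{e\notin T}z(e)\,z_{T,e}.
\end{equation}
The function $\one_{A(T)}-\one_U$ vanishes on $\partial\Lambda$, and $\nabla\one_{A(T)}$ vanishes on $T$. Hence
\begin{equation}\label{cross}
\langle\nabla\one_U,z_{T,e}\rangle=\langle\nabla\one_{A(T)},z_{T,e}\rangle=\nabla\one_{A(T)}(e).
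\end{equation}

Choose $w\in\R^E$ close to $-\nabla\one_U$ and in general position, so that for all $T$ and all $e\notin T$,
\[
|\langle w+\nabla\one_U,z_{T,e}\rangle|<1\qquad\text{and}\qquad\langle w,z_{T,e}\rangle\ne0 .
\]
Let $s_T(e)\in\{-1,1\}$ be the sign of $\langle w,z_{T,e}\rangle$. By (\ref{cross}),
\begin{equation}\label{sign}
s_T(e)=-\nabla\one_{A(T)}(e)\qquad\text{whenever }\nabla\one_{A(T)}(e)\ne0.
\end{equation}
Define
\begin{align*}
Y_T&=\{y\in\R^E:\ |y(e)|<\tfrac12\text{ for }e\in T,\ \ y(e)=\tfrac12s_T(e)\text{ for }e\notin T\},\\
\mathcal{C}_T&=\{\phi\in\R^\Lambda:\ \nabla^*\nabla\phi=\nabla^*y\text{ for some }y\in Y_T\}.
\end{align*}

\begin{lemma}\label{tile}
The sets $\mathcal{C}_T$ are pairwise disjoint subsets of $K$, and each has volume $1/Z$.
\end{lemma}

\begin{proof}
The inclusion $\mathcal{C}_T\subset K$ follows from Lemma \ref{cert}. The restriction of $\nabla^*$ to $\R^T$ is the incidence matrix of a tree with the root removed, so it has determinant $\pm1$. Thus $\nabla^*Y_T$ has volume $1$. The map $\phi\mapsto\nabla^*\nabla\phi$ is affine, and its linear part is the Dirichlet Laplacian. Therefore $\mathrm{vol}(\mathcal{C}_T)=1/Z$.

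Let $y\in Y_T$, and let $y'\in[-\frac12,\frac12]^E$ satisfy $\nabla^*y'=\nabla^*y$. By (\ref{basis}),
\[
\langle w,y'-y\rangle=\sum_{e\notin T}\big(y'(e)-\tfrac12s_T(e)\big)\langle w,z_{T,e}\rangle .
\]
Every term is nonpositive. If all of them vanish, then $y'=y$ off $T$, and so $y'=y$ by (\ref{basis}). Hence $y$ is the unique maximizer of $\langle w,\cdot\rangle$ among the points of $[-\frac12,\frac12]^E$ with the same image under $\nabla^*$. It follows that a point $\phi\in\mathcal{C}_T$ determines $y$. It then determines $T=\{e:|y(e)|<\frac12\}$, so the sets are disjoint.
\end{proof}

\begin{theorem}\label{law}
There is a uniform spanning tree $\T$ of the wired graph of $\Lambda$, which is a function of $\omega$, such that almost surely
\[
\phi^{g+\one_U}=\phi^g+\one_{A(\T)} .
\]
In particular, $W$ is the set of edges of $E$ with exactly one endpoint in $A(\T)$, and its law does not depend on $g$.
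\end{theorem}

\begin{proof}
By Lemmas \ref{unif} and \ref{tile}, the $Z$ events $\{\phi^g\in\mathcal{C}_T\}$ are disjoint and each has probability $1/Z$. So exactly one of them occurs almost surely. Let $\T$ be the corresponding tree; it is uniform. By (\ref{sign}), every $y\in Y_\T$ satisfies (\ref{sat}) with $A=A(\T)$. Lemma \ref{cert} shows that $\phi^g+\one_{A(\T)}$ is a ground state with boundary values $g+\one_U$, and this ground state is almost surely unique.
\end{proof}

From now on we write $\T=\T_\Lambda$ and work with the tree alone.

\section{Separation of neighboring branches}

In this section we estimate, from above and from below, the probability that the branches of two neighboring vertices stay apart.

\subsection{Upper bound}

Let $J(u,r)$ be the event that some neighbor of $u$ is not joined to $u$ by a path of the tree lying inside $B(u,r)$. The two endpoints of an edge of $W$ cannot be joined by a path of $\T$ inside $\Lambda$. Hence
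\begin{equation}\label{wallJ}
\{u\text{ is an endpoint of an edge of }W\}\subset J(u,r)\qquad\text{whenever }u\in B(u,r)\subset\Lambda .
\end{equation}

\begin{lemma}\label{upper}
There is a function $p$, depending only on $d$, such that
\[
\PP\big(J(u,r)\mid\F_{B(u,r)}\big)\le p(r)\qquad\text{whenever }u\in B(u,r)\subset\Lambda .
\]
If $d=3$, then $p(r)\le Cr^{-\alpha}$. If $d=4$, then $p(r)\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
The event $J(u,r)$ is decreasing. By (\ref{dom}), we can take $p(r)$ to be the probability of $J(0,r)$ for the wired tree of $B=B(0,r)$. Also by (\ref{dom}), $p$ is nonincreasing.

Let $d=3$. We may assume that $r\ge2$ is an integer. Run Wilson's algorithm from $0$, and then from a neighbor $v$. The two vertices are joined inside $B$ if the second walk hits $\gamma_B$ before it leaves $B$. Otherwise, either it misses $\gamma_B$ altogether, or it leaves $B$ at the endpoint of $\gamma_B$. Averaging over $v$ amounts to starting the second walk at $0$ and omitting time $0$. Therefore
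\[
p(r)\le6\Big(\Es(r)+\max_{x\in\partial B}\PP(S'(\tau_B')=x)\Big)\le Cr^{-\alpha}+Cr^{-2},
\]
by Lemma \ref{known}(a) and the bound on harmonic measure in \cite[Lemma 1.7.4]{La91}.

Let $d=4$. As $r\to\infty$, the wired trees of $B(0,r)$ converge locally to a connected spanning tree of $\Z^4$; see \cite{Pe91} and \cite[Chapter 10]{LP16}. Given $\epsilon>0$, there is thus an $r_0$ such that $J(0,r_0)$ has probability less than $\epsilon$ for the limit. Since $J(0,r)\subset J(0,r_0)$ for $r\ge r_0$, we get $\limsup_{r\to\infty}p(r)\le\epsilon$.
\end{proof}

\subsection{Lower bound}

In this subsection $d=3$. We have to direct the two branches to prescribed parts of the boundary. The first lemma is known, see \cite{BJ19}; we include its short proof.

\begin{lemma}\label{half}
Let $m\ge1$ be an integer, let $\sigma$ be the exit time of $S$ from $Q_m$, and let $G$ be the event that the first coordinate of $S(\sigma)$ is $m+1$. For every $V\subset\{x\in\Z^3:x_1\le0\}$,
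\[
\PP\big(G,\ S[1,\sigma]\cap V=\emptyset\big)\ge\tfrac16\,\PP\big(S[1,\sigma]\cap V=\emptyset\big).
\]
\end{lemma}

\begin{proof}
Let $f(x)$ be the probability of $G$ for a walk started at $x$, so that $f(0)=1/6$. Run the walk in continuous time, where its coordinates are independent. Translating the first coordinate to the right can only help $G$. By reflection coupling, the exit time of each other coordinate from $[-m,m]$ is stochastically largest when it starts at $0$. Hence $f(x)\le1/6$ whenever $x_1\le0$. The strong Markov property gives
\[
\PP\big(G,\ S[1,\sigma]\cap V\ne\emptyset\big)\le\tfrac16\,\PP\big(S[1,\sigma]\cap V\ne\emptyset\big).
\]
Subtracting this from $\PP(G)=1/6$ proves the lemma.
\end{proof}

We call $(F_+,F_-)$ a pair of targets for a cube $z+Q_n$ if $F_+$ and $F_-$ are squares of side $n/2$, each contained in a face of $\partial(z+Q_n)$, whose centres are at distance at least $n$.

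\begin{lemma}\label{steer}
Let $n$ be sufficiently large, let $(F_+,F_-)$ be a pair of targets for $Q_n$, and let $u\in Q_{n/2}$. Let $S,S'$ be independent simple random walks from $u$, stopped on leaving $Q_n$. With probability at least $cn^{-\alpha}$, the walk $S$ ends in $F_+$, the walk $S'$ ends in $F_-$, and $S'$ does not visit $\LE(S)$ after time $0$.
\end{lemma}

\begin{proof}
Translate so that $u=0$, and let $D\supset Q_{n/2}$ be the translated cube. Put $R=\lfloor n/(8\kappa)\rfloor$. Stop $\gamma_D$ and $S'$ when they first leave $Q_R$, and define $\lambda,\lambda',a,b$ as in Lemma \ref{known}(b). We have $Q_{R+1}\subset B(0,2R)$ and $B(0,2\kappa R)\subset D$. By parts (b) and (c) of Lemma \ref{known}, the event (\ref{sep}) has probability at least $cn^{-\alpha}$. Fix $\lambda,\lambda'$ satisfying (\ref{sep}). It suffices to show that the conclusion has conditional probability at least $c$.

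Put $m=\lfloor\delta R/2\rfloor-1$. By (\ref{sep}), the cubes $a+Q_{m+1}$ and $b+Q_{m+1}$ are at distance at least $\delta R/2$. Exactly one coordinate of $a$ has absolute value $R+1$, and it singles out an outward face of $\partial(a+Q_m)$. The same is true for $b$.

Let $X$ be an unconditioned walk from $a$, and let $X'$ be the continuation of $S'$ from $b$. Let $q>0$ be the probability that $X$ leaves $a+Q_m$ without returning to $\lambda$. The path $\lambda$ lies in the closed half-space through $a$ opposite to the outward face. By Lemma \ref{half}, with probability at least $q/6$ the walk $X$ leaves $a+Q_m$ through the outward face without returning to $\lambda$. Independently, with probability $1/6$, the walk $X'$ leaves $b+Q_m$ through its outward face. Call the two exit points $a'$ and $b'$. Both lie in $\partial Q_{R+m+1}$.

Join $a'$ to the centre of $F_+$ by a polygonal curve $\Gamma_a$, and $b'$ to the centre of $F_-$ by a polygonal curve $\Gamma_b$. Let both curves run radially outwards until they leave $Q_{2R}$, and then continue in the shell between $Q_{2R}$ and $\partial D$. Two curves in a three-dimensional shell can pass each other. So the curves can be chosen such that, for some $\eta>0$ depending only on $\delta$ and $\kappa$:
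\begin{enumerate}
\item both have length at most $n/\eta$;
\item the sets $\Gamma_a\cup(a+Q_{m+1})$ and $\Gamma_b\cup(b+Q_{m+1})$ are at distance at least $\eta n$;
\item each curve is at distance at least $\eta n$ from $Q_{R+1}$, and from the part of $\partial D$ outside its own target.
\end{enumerate}
A walk started at the beginning of such a curve stays within distance $\eta n/3$ of it until it leaves $D$ with probability at least $c$. This follows by applying the invariance principle in a bounded number of consecutive balls along the curve.

Let $\mathcal{E}$ be the event that $X$ and $X'$ leave their small cubes as described and then follow their curves in this way. Then $\PP(\mathcal{E})\ge cq$. On $\mathcal{E}$, the walk $X$ leaves $D$ before returning to $\lambda$, and the walks end in $F_+$ and $F_-$ respectively. Moreover, (\ref{sep}) and properties 2 and 3 show that $\lambda\cup X$ is disjoint from $\lambda'\cup X'$.

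By Lemma \ref{known}(d), the rest of $\gamma_D$ is the loop erasure of $X$ conditioned to leave $D$ before returning to $\lambda$. This conditioning event contains $\mathcal{E}$ and has probability at most $q$. Hence the conditional probability of $\mathcal{E}$ is at least $c$, and the lemma follows.
\end{proof}

\section{Area of the domain wall}

In this section we prove Theorems \ref{main} and \ref{high}. We take $\Lambda=Q_L$ and $U=\{x\in\partial Q_L:x_d>0\}$, so that $W=W_L$.

\subsection{Three dimensions}

Let $D=z+Q_n\subset\Lambda$, and let $(F_+,F_-)$ be a pair of targets for $D$ with $F_+\subset U$ and $F_-\subset\partial\Lambda\setminus U$. Call a vertex $u\in z+Q_{n/2}$ \emph{split} if, for some neighbor $v$ of $u$, the tree $\T$ contains a path from $u$ to $F_+$ and a path from $v$ to $F_-$, each lying in $D$ except for its last vertex.

Let $N_D$ be the number of split vertices. It depends only on $\T\cap E(D)$. If $u$ is split, then $u\in A(\T)$ and $v\notin A(\T)$, so $uv\in W$. Distinct split vertices give distinct edges, and hence $|W\cap E(D)|\ge N_D$.

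\begin{lemma}\label{box}
There is $c_1>0$ such that, for all sufficiently large $n$ and all $u\in z+Q_{n/2}$,
\[
\PP(u\text{ is split}\mid\F_D)\ge c_1n^{-\alpha}\qquad\text{and}\qquad\PP\big(N_D\ge c_1n^{1+\beta}\mid\F_D\big)\ge c_1 .
\]
\end{lemma}

\begin{proof}
Average over the first step of $S'$ in Lemma \ref{steer}. This gives a neighbor $v$ of $u$ such that, with probability at least $cn^{-\alpha}$, a walk from $u$ leaves $D$ in $F_+$, and an independent walk from $v$ leaves $D$ in $F_-$ without hitting the loop erasure of the first.

Given $\F_D$, run Wilson's algorithm on the graph described in Sect.~\ref{ust}, first from $u$ and then from $v$. Both targets belong to the root. On the above event, both walks are therefore absorbed at the moment they leave $D$, and $u$ is split. This proves the first inequality. Since $3-\alpha=1+\beta$, it also gives
\begin{equation}\label{first}
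\EE(N_D\mid\F_D)\ge cn^{1+\beta}.
\end{equation}

Let $u,u'\in z+Q_{n/2}$ be distinct, and put $r=|u-u'|/4$. The balls $B(u,r)$ and $B(u',r)$ are disjoint and contained in $D$. Thus $J(u,r)$ is measurable with respect to $\F_{B(u',r)}$, and the $\sigma$-fields of both balls contain $\F_D$. By (\ref{wallJ}) and two applications of Lemma \ref{upper},
\[
\PP(u\text{ and }u'\text{ are split}\mid\F_D)\le C|u-u'|^{-2\alpha}.
\]
Since $2\alpha<3$, summing over $u$ and $u'$ gives
\begin{equation}\label{second}
\EE(N_D^2\mid\F_D)\le Cn^3+Cn^{6-2\alpha}\le Cn^{2(1+\beta)}.
\end{equation}
The second inequality of the lemma follows from (\ref{first}), (\ref{second}) and the Paley--Zygmund inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u\in\Lambda$ and $r=L+1-\|u\|_\infty$. Then $B(u,r)\subset\Lambda$. By (\ref{wallJ}) and Lemma \ref{upper}, $u$ is an endpoint of an edge of $W$ with probability at most $Cr^{-\alpha}$. This gives the upper bound in (\ref{point}). At most $CL^2$ vertices share each value of $r$, and $\alpha<1$, so
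\[
\EE|W|\le CL^2\sum_{r=1}^{L+1}r^{-\alpha}\le CL^{1+\beta}.
\]
For the lower bounds in (\ref{point}) and (\ref{mean}), apply Lemma \ref{box} to $D=\Lambda$, with targets in the middle of the top and bottom faces.

It remains to prove (\ref{tail}). Let $n\le L/2$ be large enough for Lemma \ref{box}. We place cubes along the line where the boundary values jump. For the integers $j$ with $(2n+2)|j|+n\le L$, let
\[
D_j=\big(L-n,\,(2n+2)j,\,0\big)+Q_n .
\]
There are $k\ge L/(8n)$ such cubes. They lie in $\Lambda$, and their edge sets $E(D_j)$ are disjoint. For $D_j$ use the targets
\[
F_\pm=\{x:\ x_1=L+1,\ |x_2-(2n+2)j|\le n/4,\ |x_3\mp n/2|\le n/4\}.
\]
They satisfy $F_+\subset U$ and $F_-\subset\partial\Lambda\setminus U$.

For $i\ne j$, the variable $N_{D_i}$ is $\F_{D_j}$-measurable. By Lemma \ref{box}, the number of indices with $N_{D_j}\ge c_1n^{1+\beta}$ stochastically dominates a binomial variable with parameters $k$ and $c_1$. Since $|W|\ge\sum_jN_{D_j}$, the Chernoff bound gives a constant $c_2>0$ such that
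\begin{equation}\label{chern}
\PP\big(|W|<c_2Ln^{\beta}\big)\le e^{-cL/n}.
\end{equation}

By increasing $C$, we may assume in (\ref{tail}) that $t$ exceeds a fixed large constant. Every vertical line through $\Lambda$ starts outside $A(\T)$ and ends inside it, so $|W|>L^2$. We may therefore also assume that $t\le L^{\beta-1}$. Take
\[
n=\lfloor L(c_2t)^{-1/\beta}\rfloor+1 .
\]
For large $L$ we have $cL^{1/\beta}\le n\le L/2$, so (\ref{chern}) applies. Moreover $c_2Ln^\beta>L^{1+\beta}/t$ and $L/n\ge ct^{1/\beta}$, and (\ref{tail}) follows.
\end{proof}

\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem \ref{high}]
Let $d=4$ and fix an integer $r\ge1$. At most $CrL^3$ vertices $u\in\Lambda$ fail to satisfy $B(u,r)\subset\Lambda$. By (\ref{wallJ}) and Lemma \ref{upper},
\[
\EE|W|\le Cp(r)L^4+CrL^3.
\]
Divide by $L^4$, let $L\to\infty$, and then let $r\to\infty$.

Let $d\ge5$ and $u\in Q_{L/2}$. Put $v=u-\mathbf{e}_d$, where $\mathbf{e}_d$ is the last coordinate vector. Fix an integer $k\ge1$ and assume that $L\ge8k$. With probability $(2d)^{-2k}$, a walk from $u$ begins with $k$ steps straight up, and an independent walk from $v$ begins with $k$ steps straight down. Condition on this event.

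The two walks then continue independently from points of $Q_{3L/4}$ at distance $2k+1$. With probability at least some $c_3>0$ not depending on $k$, the first leaves $\Lambda$ through the top face and the second through the bottom face. The Green's function of $\Z^d$ is at most $C(1+|x-y|)^{2-d}$. Hence the expected number of vertices visited by both walks, including the initial segments, is at most
\[
Ck^{4-d}+Ck^{3-d}.
\]
Choose $k$ so that this is less than $c_3/2$. Then, with probability at least $(2d)^{-2k}c_3/2$, the two walks are disjoint and end on the top and bottom faces respectively. By Wilson's algorithm, $uv\in W$ with at least this probability. Summing over $u\in Q_{L/2}$ proves the theorem.
\end{proof}

\end{document}
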